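\documentclass{article}
\usepackage{amsmath,amssymb,amsthm}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{dfn}[thm]{Definition}
\newtheorem{ex}[thm]{Example}
\newtheorem{rem}[thm]{Remark}
\newtheorem{property}[thm]{Property}
\numberwithin{equation}{section}
\def\cM{{\mathcal M}}\def\cN{{\mathcal N}}\def\cV{{\mathcal V}}
\def\cZ{{\mathcal Z}}\def\cO{{\mathcal O}}
\def\bE{{\mathbb E}}\def\bL{{\mathbb L}}\def\A{{\mathbb A}}
\def\Z{{\mathbb Z}}\def\Q{{\mathbb Q}}\def\C{{\mathbb C}}
\def\g{{\mathfrak g}}\def\fr{{\rm fr}}\def\ev{{\rm ev}}
\def\git{/\!\!/}\def\ov{\overline}
\DeclareMathOperator{\res}{res}\DeclareMathOperator{\Ob}{Ob}
\DeclareMathOperator{\CH}{CH}\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Hom}{Hom}\DeclareMathOperator{\End}{End}
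\DeclareMathOperator{\rank}{rank}\DeclareMathOperator{\Coker}{Coker}

\begin{document}
\title{Integral virtual classes and Gromov--Witten invariants\\ in algebraic cobordism}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Let $\cM$ be a quotient stack in characteristic zero, with a quasi-projective good moduli space $M$ and a perfect obstruction theory. We define a virtual class $[\cM]^\Omega$ in the algebraic cobordism $\Omega_*(M)$, without denominators. It is deformation invariant, it refines the Behrend--Fantechi class where $\cM$ has no stabilizers, and it is characterized by three axioms.

For stable maps this gives a purely algebraic definition of cobordism-valued Gromov--Witten invariants of all smooth projective varieties, which solves a problem of Abouzaid and Bai. The stabilizers may be infinite, so we also obtain integral virtual classes on moduli spaces of semistable sheaves on surfaces, when strictly semistable sheaves are present.

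As in Joyce's M-homology, a cycle carries its defining equations and these are never made transverse.
\end{abstract}

\setcounter{tocdepth}{2}
\tableofcontents

\section{Introduction}\label{s1}

The virtual class of Li--Tian \cite{LT} and Behrend--Fantechi \cite{BF} gives weight $1/|\Gamma|$ to a point with automorphism group $\Gamma$, so on a coarse moduli space it has rational coefficients. Kontsevich \cite[\S1.5]{Kon} suggested that Gromov--Witten invariants should take values in complex cobordism. Abouzaid and Bai \cite{AB} defined integral invariants of this kind for closed symplectic manifolds, using $C^\infty$ perturbations. In \cite[\S1.5]{AB} they pose the open problem of defining cobordism-valued Gromov--Witten invariants within algebraic geometry, building on \cite{LT,BF}. The obstacle they name is that their general position argument has no evident algebraic counterpart.

We solve this problem by constructing a virtual class in the algebraic cobordism of Levine and Morel \cite{LM}. The construction has three features:
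\begin{itemize}
\item It is integral, and works over any field of characteristic zero.
\item Its input is an obstruction theory in the sense of \cite{BF}. No global Kuranishi chart or derived structure is needed.
\item It allows stabilizers of positive dimension, whereas \cite{AB} and the earlier integral theories \cite{FO,Par,BX} require finite ones.
\end{itemize}

We follow Joyce \cite{Joy1} in avoiding generic perturbations. An M-chain in his sense is a quadruple $[V,n,s,t]$, in which an equation $s:V\to\mathbb R^n$ is kept as part of the chain and need not be transverse. The chain is unchanged by adding a variable together with an equation which solves for it. Joyce proposes to regard Kuranishi charts as such chains, over $\Z$ if the isotropy groups are trivial and over $\Q$ otherwise. To remove the denominators we use a different equation. We take all equivariant perturbations of a chart at once, resolve the free part of their universal zero set, and keep the equation which says that \emph{the perturbation is zero}. This turns a chart with stabilizers into a quadruple with none, and no generic perturbation is chosen.

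Section \ref{s11} states the definition and the main theorem, \S\ref{s12} its applications, and \S\ref{s13} the relation to earlier work. Section \ref{s2} gives background. The main theorem is proved in \S\ref{s3} and applied in \S\ref{s4}, with three longer proofs postponed to \S\ref{s5}.

\subsection{The definition of the integral virtual class}\label{s11}

Fix a field $k$ of characteristic zero. Fix also a \emph{resolution functor}. This assigns to each reduced $k$-scheme $W$ of finite type a projective birational morphism $\res W\to W$, with $\res W$ smooth, which is an isomorphism over the smooth locus, and which satisfies $\res W'=W'\times_W\res W$ for all smooth morphisms $W'\to W$. Such functors exist \cite[Th.~1.2.1]{Tem}.

\begin{dfn}\label{d11}
Let $B$ be a smooth affine $k$-scheme of pure dimension. The main case is $B=\Spec k$. A \emph{virtually smooth stack} over $B$ is a pair $(\cM,\phi)$ as follows.
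\begin{itemize}
\item[(i)] $\cM$ is the quotient of an algebraic space by ${\rm GL}_N$. It is of finite type over $B$, has affine diagonal, and has a good moduli space $\pi:\cM\to M$ in the sense of \cite{Alp}, with $M$ quasi-projective. For a separated Deligne--Mumford stack, $M$ is the coarse space.
\item[(ii)] $\phi:\bE\to\bL_\cM:=\tau_{\ge-1}L_{\cM/B}$ is a \emph{perfect obstruction theory}. That is, $\bE$ is perfect of amplitude $[-1,1]$ and constant rank, $H^0(\phi)$ and $H^1(\phi)$ are isomorphisms, and $H^{-1}(\phi)$ is surjective.
\end{itemize}
The \emph{virtual dimension} is $d=\rank\bE+\dim B$. The \emph{obstruction sheaf} $\Ob$ is the cokernel of the Kodaira--Spencer map $T_B|_\cM\to H^1(\bE^\vee)$. The \emph{free locus} $M^\fr\subseteq M$ is the largest open set over which $\pi$ is an isomorphism.
\end{dfn}

Call a stack \emph{basic} if it has the form $[V/G]$, with $V$ affine of finite type and $G$ reductive. Its good moduli space is then $V\git G$.

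\begin{dfn}\label{d12}
Suppose first that $M$ is affine. A \emph{chart} for $(\cM,\phi)$ is a triple $(\cV,E,s)$. Here $\cV$ is a basic stack, smooth over $B$ and of pure dimension, $E$ is a vector bundle on $\cV$, and $s$ is a section of $E$ with zero locus $\cM$ which induces $\phi$ up to isomorphism. Write $Y$ for the good moduli space of $\cV$.

Choose a \emph{perturbation space}: a finite-dimensional vector space $A$ with a linear map $A\to\Gamma(\cV,E)$ whose image generates $\Gamma(\cV,E)$ over $\cO(Y)$. Put
\begin{equation}\label{e11}
Z=\ov{\bigl\{(y,a)\in Y^\fr\times A:\ s(y)+a(y)=0\bigr\}}\subseteq Y\times A,
\end{equation}
with its reduced structure. Let $a:\res Z\to A$ and $t:\res Z\to Y$ be the projections. Then $t$ maps $a^{-1}(0)$ into $M$, and the \emph{class of the chart} is
\begin{equation}\label{e12}
[\res Z,\dim A,a,t]:=t_*\,a^![\res Z]\in\Omega_d(M),
\end{equation}
where $a^!$ is the refined Gysin map of $\{0\}\hookrightarrow A$.

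For general $M$, choose a torsor $p:J\to M$ under a vector bundle with $J$ affine, which exists by \cite{Jou}. Then $p^*$ is an isomorphism on $\Omega_*$. Define $[\cM]^\Omega\in\Omega_d(M)$ by requiring $p^*[\cM]^\Omega$ to be the class of a chart for $\cM\times_MJ$.
\end{dfn}

The obstruction theories on the fibre products above and below are described in \S\ref{s23}. Here is our main result.

\begin{thm}\label{t13}
The class $[\cM]^\Omega\in\Omega_d(M)$ is well defined, and depends only on $\cM$ and the isomorphism class of $\phi$. It is the unique assignment of classes to virtually smooth stacks satisfying {\bf(a)}--{\bf(c)}:
\begin{itemize}
\item[\bf(a)] {\rm(Normalization.)} If $\pi_*\Ob=0$, then $M^\fr$ is smooth of dimension $d$, and $[\cM]^\Omega=[\res\ov{M^\fr}\to M]$.
\item[\bf(b)] {\rm(Locality.)} If $p:N\to M$ is smooth of constant relative dimension and $N$ is affine, then $[\cM\times_MN]^\Omega=p^*[\cM]^\Omega$.
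\item[\bf(c)] {\rm(Deformation invariance.)} If $f:B\to\A^r$ is smooth and $B'=f^{-1}(0)$, then $[\cM\times_BB']^\Omega=f^![\cM]^\Omega$.
\end{itemize}
The image $[\cM]^\Z$ of $[\cM]^\Omega$ in the integral Chow group $\CH_d(M)$ is independent of the resolution functor. It also satisfies:
\begin{itemize}
\item[\bf(d)] The restriction of $[\cM]^\Z$ to $M^\fr$ is the Behrend--Fantechi class of $M^\fr$.
\item[\bf(e)] $[\cM_1\times\cM_2]^\Z=[\cM_1]^\Z\times[\cM_2]^\Z$.
\end{itemize}
\end{thm}

The hypothesis in (a) is much weaker than $\Ob=0$. It allows $\cM$ to be singular and to have components of excess dimension.

\subsection{Applications in enumerative geometry}\label{s12}

Let $X$ be a smooth projective variety, and $\cM=\ov\cM_{g,n}(X,\beta)$ its stack of stable maps, with $2g-2+n>0$. Write $\ov M_{g,n}$ for the coarse space of stable curves. Pushing $[\cM]^\Omega$ forward by stabilization and evaluation defines
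\begin{equation}\label{e13}
GW^\Omega_{g,n,\beta}(X)\in\Omega_d\bigl(\ov M_{g,n}\times X^n\bigr),\qquad d=(1-g)(\dim X-3)+c_1(X)\cdot\beta+n.
\end{equation}
For other $g,n$ we omit the factor $\ov M_{g,n}$.

\begin{thm}\label{t14}
The classes \eqref{e13} are invariant under deformation: in a smooth projective family over $B$, the classes of the fibres over $k$-points are the Gysin restrictions of a single class on the family. If $\cM$ is unobstructed and has no automorphisms, then \eqref{e13} is the class of the smooth projective scheme $\cM$. If $\cM$ has no automorphisms but is possibly obstructed, then \eqref{e13} maps to the usual Gromov--Witten class in $\CH_d$.
\end{thm}

When $k=\C$, taking complex points sends \eqref{e13} to a class in the complex bordism group $MU_{2d}(\ov M_{g,n}\times X^n)$. The algebraic class carries more information. For example, Corollary \ref{c41} shows that integral two-point invariants annihilate zero-cycles of degree zero on $X$ over every extension field.

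\begin{thm}\label{t15}
Let $k$ be algebraically closed and $(S,H)$ a polarized smooth projective surface. Let $M$ be the moduli scheme of Gieseker semistable sheaves of rank $r>0$, determinant $L$ and second Chern class $c_2$. Then $M$ carries a class in $\Omega_d(M)$, where
\[
d=2rc_2-(r-1)L^2-(r^2-1)\chi(\cO_S),
\]
which is invariant under deformations of $(S,H,L)$. Its image in $\CH_d(M)$ restricts to the usual virtual class on the stable locus. If all trace-free groups ${\rm Ext}^2(F,F)_0$ vanish, it is the class of the resolution of the closure of the stable locus.
\end{thm}

\begin{rem}
We do not prove that our classes over $\C$ equal the symplectic ones of \cite{BX,AB}. That would require comparing algebraic and symplectic Kuranishi charts, and in cobordism matching the resolution algorithms as well. Nor do we claim a splitting axiom for \eqref{e13}. Example \ref{x36} shows that the class is not additive on sums of Cartier divisors, which is what the usual proof of that axiom uses.
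\end{rem}

\subsection{Related work}\label{s13}

Fukaya and Ono \cite{FO} proposed to get integers from orbifold moduli spaces by perturbing with equivariant complex polynomials and counting only the free zeros. Parker \cite{Par} developed this, and Bai and Xu \cite{BX} carried it out in integral homology. The universal zero set of equivariant polynomials goes back to Bierstone \cite{Bie} and Field \cite{Fie}. The idea of applying functorial resolution to such zero sets to reach cobordism is due to Abouzaid and Bai \cite{AB}. Formula \eqref{e11} and the use of $\res$ are taken from this line of work. What is new is the replacement of the generic perturbation by \eqref{e12}, the proof that the result depends only on the obstruction theory, the axioms, and the extension to infinite stabilizers. Proposition \ref{p33} is an algebraic form of Mather's principle that infinitesimal stability implies stability \cite{Mat}.

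For \emph{schemes}, virtual classes in algebraic cobordism were defined by Shen \cite{She} and Lowrey--Sch\"urg \cite{LS}. The passage from obstruction theories to derived structures, which is related to Proposition \ref{p32}, was studied by Sch\"urg \cite{Sch}. Kresch \cite{Kre} and Khan \cite{Kha} construct virtual classes on the stack itself, but pushing these to a coarse space requires rational coefficients. Coates and Givental \cite{CG} defined cobordism-valued Gromov--Witten invariants over $\Q$, by Riemann--Roch.

In the presence of strictly semistable objects, invariants have been defined using pairs by Mochizuki \cite{Moc} and Joyce \cite{Joy2}. They have also been defined using Kirwan blow-ups by Kiem--Li--Savvas \cite{KLS} and Hekking--Rydh--Savvas \cite{HRS}. All of these have rational coefficients.

\section{Background on cobordism and quotient stacks}\label{s2}

\subsection{Algebraic cobordism and generators}\label{s21}

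We use the following results of \cite{LM}. For a quasi-projective scheme $W$, the group $\Omega_*(W)$ is generated by classes $[R\to W]$ with $R$ smooth and projective over $W$, and it depends only on $W_{\rm red}$. There are projective pushforwards, smooth pullbacks, and refined Gysin maps for regular embeddings. The Gysin maps are functorial, commute with each other and with pushforwards and pullbacks, and are given by fibre products in transverse situations \cite[\S6.6]{LM}. Pullback along a torsor under a vector bundle is an isomorphism \cite[\S3.6]{LM}. The natural map $\Omega_*\to\CH_*$ respects all these operations.

\begin{dfn}
A \emph{generator} over $M$ is a quadruple $(R,n,a,t)$. Here $R$ is smooth quasi-projective of pure dimension $d+n$, and $a:R\to\A^n$ is any morphism, and $t:a^{-1}(0)_{\rm red}\to M$ is projective. Its class is $[R,n,a,t]=t_*a^![R]\in\Omega_d(M)$.
\end{dfn}

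The results just quoted give two rules. The first is the analogue of the stabilization relation of \cite[\S1.1]{Joy1}.
\begin{itemize}
\item[(R1)] Let $a=(a',b)$, where $b:R\to\A^m$ is smooth along $a^{-1}(0)$. Then $[R,n,a,t]=[R',n-m,a',t]$, where $R'$ is the part of $b^{-1}(0)$ on which $b$ is smooth.
\item[(R2)] The class is unchanged on replacing $R$ by a scheme \'etale over $R$ which is isomorphic to it over $a^{-1}(0)$.
\end{itemize}

\subsection{Basic stacks}\label{s22}

We identify sheaves on $[V/G]$ with equivariant sheaves on $V$, and sections with invariant sections. The following facts are standard: (i)--(iii) come from linear reductivity and \cite{Alp}, and (iv),(v) are due to Luna \cite{Lun}.

\begin{property}\label{pr22}
Let $\cV=[V/G]$ be basic, with good moduli space $Y$.
\begin{itemize}
\item[(i)] The functor $\Gamma(\cV,-)$ is exact, and takes coherent sheaves to finite $\cO(Y)$-modules. Every coherent sheaf is a quotient of $W\otimes\cO$ for a representation $W$. Vector bundles are projective objects. Hence morphisms in the derived category out of a bounded complex of vector bundles are homotopy classes of chain maps.
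\item[(ii)] The image in $Y$ of a closed substack is closed, and is its good moduli space. Good moduli spaces commute with base change $Y'\to Y$. If $Y'$ is affine and flat over $Y$, then $\Gamma(\cV\times_YY',E)=\Gamma(\cV,E)\otimes_{\cO(Y)}\cO(Y')$. A stack as in Definition \ref{d11}(i) is basic when $M$ is affine.
\item[(iii)] Every invariant open neighbourhood of an invariant closed subscheme $P\subseteq V$ contains one of the form $\{h\ne0\}$, with $h$ an invariant function. We call passing to such a set \emph{shrinking} $V$ about $P$.
\item[(iv)] A point lies in $Y^\fr$ if and only if the closed orbit over it has trivial stabilizer. In particular, the free locus of a closed substack of $\cV$ is the intersection of its good moduli space with $Y^\fr$.
\item[(v)] (Luna's fundamental lemma.) Let $q:V'\to V$ be an equivariant morphism of smooth affine $G$-schemes. Let $P\subseteq V'$ be closed and invariant, with $q$ \'etale along $P$ and $q|_P$ a closed embedding. After shrinking $V'$ about $P$, the map $q$ is \emph{strongly \'etale}: $V'\git G\to Y$ is \'etale and $V'=V\times_Y(V'\git G)$.
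\end{itemize}
\end{property}

\begin{lem}\label{l23}
Let $q:V'\to V$ be a smooth equivariant morphism of affine $G$-schemes. Let $P\subseteq V'$ be an invariant closed subscheme with $q|_P$ a closed embedding. Then the relative tangent bundle $T_q$ has an invariant section $\kappa$ vanishing on $P$, whose derivative along the fibres of $q$ is the identity on $P$. After shrinking $V'$ about $P$, the map $\kappa^{-1}(0)\to V$ is \'etale, and the preimage of $q(P)$ in $\kappa^{-1}(0)$ is $P$.
\end{lem}

\begin{proof}
Let $I'$ be the ideal of $P$ in $V'$. As $\Omega_{P/V}=0$, the map $I'\to\Omega_q|_P$ is surjective. By projectivity, the restriction $\Omega_q\to\Omega_q|_P$ lifts to a map $\kappa:\Omega_q\to I'$. The Jacobian criterion shows that $\kappa^{-1}(0)\to V$ is \'etale along $P$. A section of an \'etale map is open, so $P$ is open and closed in the preimage of $q(P)$. Now shrink.
\end{proof}

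We call $\kappa$ a \emph{slicing section}.

\subsection{Obstruction theories}\label{s23}

Let $\cM=[P/G]\subseteq[V/G]$ be a closed embedding with ideal $I$, where $V$ is affine and smooth over $B$. Then
\begin{equation}\label{e21}
\bL_\cM\simeq\bigl[I/I^2\longrightarrow\Omega_{V/B}|_P\longrightarrow\g^\vee\otimes\cO_P\bigr]
\end{equation}
in degrees $-1,0,1$. A surjection $F\to I/I^2$ from a vector bundle defines a perfect obstruction theory, on replacing $I/I^2$ by $F$ in \eqref{e21}. If $P$ is the zero scheme of a section $s$ of $E$, the obstruction theory \emph{induced by} $s$ is that of $s:E^\vee|_P\to I/I^2$. In this case
\begin{equation}\label{e22}
d=\dim[V/G]-\rank E,\qquad \Ob=\Coker\bigl({\rm d}s:TV|_P\to E|_P\bigr).
\end{equation}

Obstruction theories pull back under base change $B'\to B$, and charts pull back with them. On a product we use the direct sum.

Now let $\cM$ be any virtually smooth stack, let $p:N\to M$ be smooth with $N$ affine, and put $\cN=\cM\times_MN$. There is a triangle $p^*\bL_\cM\to\bL_\cN\to\Omega_p$. The map $H^0(\bL_\cN)\to\Omega_p$ is onto, because $\Omega_N\to\Omega_{N/M}$ is. So the triangle splits, by Property \ref{pr22}(i). A splitting defines an obstruction theory $p^*\bE\oplus\Omega_p\to\bL_\cN$. Two splittings differ by a map $\Omega_p\to p^*\bL_\cM$, and this lifts to $p^*\bE$ since $H^0(\phi)$ is an isomorphism. Hence the obstruction theory on $\cN$ is well defined up to isomorphism. Its obstruction sheaf is $p^*\Ob$. The construction is transitive in $p$ and commutes with base change in $B$.

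\section{The integral virtual class}\label{s3}

\subsection{Charts and their classes}\label{s31}

In this subsection $M$ is affine. We first check that \eqref{e12} makes sense. Over $Y^\fr$ the map $A\otimes\cO\to E$ is surjective. So the set in braces in \eqref{e11} is an affine bundle over $Y^\fr$, smooth of dimension $d+\dim A$. Let
\[
\cZ=\{s+a=0\}\subseteq\cV\times A.
\]
By Property \ref{pr22}(ii) the image of $\cZ$ in $Y\times A$ is closed, with fibre $M$ over $a=0$. This image contains $Z$, so \eqref{e12} is the class of a generator over $M$. The definition does not use $B$.

The next proposition, proved in \S\ref{s51}, says that stabilizing a chart leaves its class unchanged.

\begin{prop}\label{p31}
{\bf(a)} The class of a chart $(\cV,E,s)$ is independent of $A$.

\smallskip\noindent{\bf(b)} Let $q:\cV'\to\cV$ be smooth, affine and of constant relative dimension. Let $\cM\hookrightarrow\cV'$ be a closed embedding lifting $\cM\hookrightarrow\cV$, and $\kappa$ a slicing section. After shrinking, $\bigl(\cV',q^*E\oplus T_q,(q^*s,\kappa)\bigr)$ is a chart for $(\cM,\phi)$ with the same class as $(\cV,E,s)$. In particular, shrinking a chart does not change its class.
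\end{prop}

In \S\ref{s52} we show that any two charts have isomorphic stabilizations, which gives:

\begin{prop}\label{p32}
Every virtually smooth stack with $M$ affine has a chart, and all its charts have the same class.
\end{prop}

The third postponed result, proved in \S\ref{s53}, is the normalization axiom for charts.

\begin{prop}\label{p33}
If $\Gamma(\cM,\Ob)=0$, then every chart has class $[\res\ov{M^\fr}\to M]$.
\end{prop}

\begin{lem}\label{l34}
Let $p:N\to M$ be a smooth morphism of affine schemes, of constant relative dimension. Then the class of a chart for $\cM\times_MN$ is the pullback of the class of a chart for $\cM$.
\end{lem}

\begin{proof}
Take a chart $(\cV,E,s)$ for $\cM$. Smooth algebras lift along surjections of rings \cite[Tag 07M8]{Sta}, so $N=M\times_Y\tilde Y$ for a smooth affine $\tilde Y\to Y$. We may assume it has constant relative dimension. Then $(\cV\times_Y\tilde Y,E,s)$ is a chart for $\cM\times_MN$. Indeed, splitting $\Omega_{\tilde Y}\to\Omega_{\tilde Y/Y}$ identifies its obstruction theory with $p^*\bE\oplus\Omega_p$.

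By Property \ref{pr22}(ii) the same $A$ is a perturbation space. Free loci, reduced closures and $\res$ commute with smooth base change, so $\res Z$ is replaced by $\res Z\times_Y\tilde Y$. Finally, $a^!$ and $t_*$ commute with smooth pullback.
\end{proof}

\subsection{Proof of Theorem \ref{t13}}\label{s32}

For affine $M$, write $\langle\cM\rangle$ for the common class of its charts.

\smallskip\noindent{\it The class is well defined, and\/ {\rm(b)} holds.}
Let $J\to M$ be as in Definition \ref{d12}, and $p:N\to M$ as in (b). The scheme $J\times_MN$ is affine and smooth over both $J$ and $N$. By Lemma \ref{l34}, the classes $\langle\cM\times_MJ\rangle$ and $\langle\cM\times_MN\rangle$ have the same pullback to it. Pullback from $N$ to $J\times_MN$ is an isomorphism, so
\[
\langle\cM\times_MN\rangle=p^*[\cM]^\Omega.
\]
Taking $N$ to be a second torsor shows that $[\cM]^\Omega$ is independent of $J$. Taking $N=M$ shows that $[\cM]^\Omega=\langle\cM\rangle$ for affine $M$. Thus (b) holds. Applying (b) to a torsor over an open subset shows that $[\cM]^\Omega$ is compatible with restriction to all open subsets of $M$.

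Each of (a),(c),(d),(e) can be checked after pullback to an affine torsor. So from now on $M$ is affine.

\smallskip\noindent{\it Part\/ {\rm(a)}.}
Over $M^\fr$ the sheaf $\Ob$ equals $\pi_*\Ob=0$, so $M^\fr$ is smooth of dimension $d$ by \eqref{e22}. The rest is Proposition \ref{p33}.

\smallskip\noindent{\it Part\/ {\rm(c)}.}
Let $(\cV,E,s)$ be a chart for $\cM$, and put $\cV'=\cV\times_BB'$ and $\cM'=\cM\times_BB'$. Then $(\cV',E,s)$ is a chart for $\cM'$ over $B'$. Regard it instead as a chart over $\Spec k$, and compare it with $(\cV,E\oplus\cO^r,(s,f))$. Restriction from $\cV$ to $\cV'$ maps the obstruction theory of the second onto that of the first, with acyclic kernel $[\cO^r\overset{\rm id}\to\cO^r]$. So they have the same class, by Proposition \ref{p32} over $\Spec k$.

For the second chart use the perturbation space $A\oplus k^r$, where $k^r$ consists of constant sections. Then \eqref{e11} is the graph of $-f:Z\to\A^r$. Its class is
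\[
[\res Z,\dim A+r,(a,-f),t]=f^![\res Z,\dim A,a,t],
\]
as required.

\smallskip\noindent{\it Uniqueness.}
Suppose that another assignment satisfies (a)--(c). By (b) it is determined by its values for affine $M$. Choose a chart and a perturbation space. The section $s+a$ on $\cV\times A$ makes $\cZ$ a virtually smooth stack over $B\times A$. By \eqref{e22} its obstruction sheaf is a quotient of $\Coker(A\otimes\cO\to E)$, which has no nonzero sections, by the choice of $A$ and Property \ref{pr22}(i),(ii). So (a) forces the class of $\cZ$ to be $[\res Z]$. Then (c), for the projection $B\times A\to A$, forces the class of $\cM$ to be \eqref{e12}.

\smallskip\noindent{\it Parts\/ {\rm(d)} and\/ {\rm(e)}.}
The image of \eqref{e12} in $\CH_d(M)$ is $a^![Z]$, which does not involve $\res$.

For (d) we may assume that $M=M^\fr$, and shrink the chart so that $\cV=Y=Y^\fr$. Then $Z$ is the transverse zero locus of the section $s+a$ on $Y\times A$. Write $0_E^!$ for the Gysin map of the zero section of $E$. As Gysin maps commute,
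\[
a^![Z]=a^!\,0_E^![Y\times A]=0_E^!\,a^![Y\times A]=0_E^![Y].
\]
This is the localized top Chern class of $s$, which is the Behrend--Fantechi class \cite[\S\S6--7]{BF}. That class is also compatible with smooth pullback, so (d) follows.

For (e), the product of two charts is a chart, with perturbation space $A_1\oplus A_2$. Its free locus is $Y_1^\fr\times Y_2^\fr$. Hence $Z=Z_1\times Z_2$, which proves (e). \qed

\subsection{Examples}\label{s33}

\begin{ex}\label{x35}
Suppose that $\cM$ is smooth over $k$ and $M^\fr=\emptyset$. Then $[\cM]^\Omega=0$ for every obstruction theory. Indeed, for affine $M$ each connected component of $\cM$ has a chart with $\cV$ equal to that component and $s=0$, by Step 1 of \S\ref{s52}. For this chart $Z=\emptyset$.
\end{ex}

\begin{ex}\label{x36}
Let $\cV=[\A^1/\{\pm1\}]$ and $s=x^m$ with $m\ge1$, a section of the line bundle of weight $(-1)^m$. Then $Y=\Spec k[u]$ with $u=x^2$. Take $A$ to be spanned by $1$ if $m$ is even, and by $x$ if $m$ is odd. Then $Z=\{u^{\lfloor m/2\rfloor}+a=0\}$, so $[\cM]^\Omega$ has degree $\lfloor m/2\rfloor$. The Behrend--Fantechi class has degree $m/2$. Note that our class can be nonzero although $M^\fr$ is empty.
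\end{ex}

\begin{ex}
Let $\mathbb G_m$ act on $\A^2$ with weights $1,-1$, and let $s=x(xy)^j$ with $j\ge0$. Then $Y=\Spec k[u]$ with $u=xy$, and $Y^\fr=\{u\ne0\}$. The space $M$ is a single point, whose closed orbit has stabilizer $\mathbb G_m$. With $A$ spanned by $x$ we get $Z=\{u^j+a=0\}$, so the class has degree $j$.
\end{ex}

\section{Stable maps and semistable sheaves}\label{s4}

A derived stack which is quasi-smooth over $B$ induces a perfect obstruction theory on its truncation, by restricting its cotangent complex, and this commutes with base change \cite{STV}. We use this only to describe the standard obstruction theories in families.

\subsection{Gromov--Witten invariants}\label{s41}

\begin{proof}[Proof of Theorem \ref{t14}]
Let $\mathcal X\to B$ be smooth and projective. Let $\cM$ be an open and closed substack of the stack of stable maps to its fibres, of finite type and constant virtual dimension. It is a separated Deligne--Mumford quotient stack, and its coarse space is projective over $B$ \cite{FP}. It has a quasi-smooth enhancement \cite{STV}, whose obstruction theory is the absolute form of that in \cite{Beh}. So $\cM$ is virtually smooth over $B$, and \eqref{e13} is defined.

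After shrinking $B$, a given $k$-point is the zero locus of an \'etale map $B\to\A^r$. Deformation invariance now follows from Theorem \ref{t13}(c), since Gysin maps commute with projective pushforward. The other two assertions are Theorem \ref{t13}(a),(d).
\end{proof}

The next result uses both that the class is integral and that it is algebraic.

\begin{cor}\label{c41}
Let $k$ be algebraically closed and $\cM=\ov\cM_{0,n}(X,\beta)$ with $n\ge2$. Suppose that $\gamma\in\CH^*(X^n)$ and $N\in\Z$ satisfy
\[
(\ev_1,\ev_2)_*\bigl(\ev^*\gamma\cap[\cM]^\Z\bigr)=N\,[X\times X].
\]
Then $N$ annihilates the degree zero part of $\CH_0(X_K)$ for every field $K\supseteq k$.
\end{cor}

\begin{proof}
Let $x,y\in X(K)$. Gysin restriction gives a zero-cycle of degree $N$ on the fibre of $M_K$ over $(x,y)$. Consider a closed point of this fibre, with residue field $K'$. It represents a stable map $f:C\to X$ over $\ov{K'}$ which is isomorphic to its Galois conjugates.

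There is a unique chain of components of $C$ joining the first two marked points. So the images of its components and nodes are defined over $K'$. The normalization of each nonconstant image has genus zero, and the two special points of the component map to $K'$-points on it. Hence $x=y$ in $\CH_0(X_{K'})$.

Taking norms gives $N(x-y)=0$ in $\CH_0(X_K)$. This holds for all $K$. As $X(k)\ne\emptyset$, every zero-cycle of degree zero is a sum of norms of such differences.
\end{proof}

\begin{ex}
Let $X$ be a general quintic threefold over $\C$. By Katz \cite{Kat}, it contains $2875$ disjoint lines and $609250$ smooth conics, all with normal bundle $\cO(-1)^2$. So $\ov\cM_{0,0}(X,2)$ consists of $609250$ reduced points and $2875$ copies of $\ov\cM_{0,0}(\mathbb P^1,2)$. The latter stack is smooth, and each of its points has an involution, so it contributes zero by Example \ref{x35}. Thus the degree two integral invariant of every smooth quintic is $609250$. The rational invariant is $609250+2875/8$.
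\end{ex}

\subsection{Sheaves on surfaces}\label{s42}

\begin{proof}[Proof of Theorem \ref{t15}]
The stack of semistable sheaves $F$ with an isomorphism $\det F\cong L$ has a quasi-smooth enhancement, with tangent complex $R\!\Hom(F,F)_0[1]$ \cite{STV}. The scalars $\mu_r$ act trivially on this complex and on the cotangent complex of the stack. So the obstruction theory descends to the rigidification $\cM$ along $\mu_r$.

This $\cM$ is the quotient of a subscheme of a Quot scheme by a projective linear group, and its good moduli space is $M$ \cite[\S4.3]{HL}. A polystable sheaf has trivial stabilizer in $\cM$ exactly when it is stable. So $M^\fr$ is the stable locus. The fibres of $\Ob$ are the spaces ${\rm Ext}^2(F,F)_0$, and Riemann--Roch gives the stated $d$. All this holds in families over $B$, so the theorem follows from Theorem \ref{t13}(a),(c),(d).
\end{proof}

\section{Proofs of results in \S\ref{s3}}\label{s5}

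\subsection{Proof of Proposition \ref{p31}}\label{s51}

Write $\cV=[V/G]$ and $\cM=[P/G]$. As $q$ is affine, $\cV'=[V'/G]$ with $V'$ affine. By Lemma \ref{l23}, after shrinking, the zero scheme of $(q^*s,\kappa)$ is $P$. Pullback by $q$ embeds the obstruction theory of $s$ in that of $(q^*s,\kappa)$, compatibly with the maps to $\bL_\cM$. The quotient is the acyclic complex $[\Omega_q|_P\overset{\rm id}\to\Omega_q|_P]$. So the new triple is a chart for $(\cM,\phi)$.

Let $A$ be a perturbation space for $E$ on $\cV$. Let $A_1$ and $A_2$ be perturbation spaces for $T_q$ and $q^*E$ on $\cV'$. Then $A'=A\oplus A_1\oplus A_2$ is one for the new chart. Let $Z'$ be the scheme \eqref{e11} defined by $A'$. We show that $Z$ and $Z'$ give the same class. The case $q={\rm id}$, $A_1=0$ then shows that $A$, $A\oplus A_2$ and $A_2$ all give the same class, which is (a). The general case gives (b).

First we solve the added equations. Put
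\[
S=\{\kappa+a_1=0\}\subseteq V'\times A_1.
\]
The fibrewise derivative of $\kappa$ is invertible on $P$, so $(q,a_1):S\to V\times A_1$ is \'etale along $P\times\{0\}$. It is also a closed embedding on $P\times\{0\}$. By Property \ref{pr22}(v), we may shrink $S$ about $P\times\{0\}$ so that it is strongly \'etale. This replaces $Z'$ by an open neighbourhood of its zero fibre, which is harmless by (R2). Write $\Sigma=S\git G$. Then $\Sigma\to Y\times A_1$ is \'etale, and $\Sigma^\fr$ is the preimage of $Y^\fr\times A_1$.

Next we absorb $A_2$ into $A$. By Property \ref{pr22}(ii), $A$ generates the invariant sections of $q^*E$ on $S$ over $\cO(\Sigma)$. So there is a morphism $\gamma:\Sigma\to\Hom(A_2,A)$ such that each $a_2\in A_2$ restricts on $S$ to $q^*(\gamma a_2)$. The remaining equation on $S\times A\times A_2$ is then
\[
q^*(s+a+\gamma a_2)=0.
\]
Consider the map
\[
\Theta:\Sigma\times A\times A_2\longrightarrow Y\times A\times A_1\times A_2,\qquad
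(x,a,a_2)\longmapsto\bigl(q(x),\,a+\gamma(x)a_2,\,a_1(x),\,a_2\bigr).
\]
It is \'etale, being a shear followed by an \'etale map. By Property \ref{pr22}(iv) and the equation above, $Z'=\Theta^{-1}(Z\times A_1\times A_2)$. Functoriality of $\res$ gives
\[
\res Z'=\Theta^*\bigl(\res Z\times A_1\times A_2\bigr).
\]

Thus $(a_1,a_2)$ is smooth on $\res Z'$, and we may cancel these equations by (R1). What remains is $\res Z\times_Y\Sigma_0$ with its original equation $a$, where $\Sigma_0=\{a_1=0\}\subseteq\Sigma$. The map $\Sigma_0\to Y$ is \'etale. It is an isomorphism over $M$, because $(q^*s,\kappa)$ has zero scheme $P$. So (R2) completes the proof. \qed

\subsection{Proof of Proposition \ref{p32}}\label{s52}

Call a closed embedding of $\cM=[P/G]$ in a basic stack $\cV=[V/G]$, smooth over $B$ and of pure dimension, an \emph{ambient stack}. One exists: embed $P$ equivariantly in $U\times B$, for a representation $U$. Let $I$ be the ideal of $P$, and write
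\[
\Omega^\bullet=\bigl[\Omega_{V/B}|_P\to\g^\vee\otimes\cO_P\bigr]
\]
for the subcomplex of \eqref{e21} in degrees $0$ and $1$. We use Property \ref{pr22}(i) throughout.

\smallskip\noindent{\bf Step 1.} {\it On any ambient stack, $\phi$ is defined by a surjection $F\to I/I^2$ from a vector bundle $F$ on $\cM$.}

The cone of $\phi$ has cohomology only in degree $-2$, so every map from $\Omega^\bullet$ to it is zero. Hence the inclusion $\Omega^\bullet\to\bL_\cM$ lifts to $\bE$. The cone of the lift is perfect of amplitude $[-1,1]$, with $H^0=H^1=0$. So it is $F[1]$ for a vector bundle $F$, and $\bE\simeq[F\to\Omega^\bullet]$.

Represent $\phi$ by a chain map. Its restriction to $\Omega^\bullet$ is homotopic to the inclusion. Extending the homotopy by zero on $F$, we may assume that the restriction equals the inclusion. The component $F\to I/I^2$ is then surjective, because the cone of $\phi$ has no cohomology in degree $-1$.

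\smallskip\noindent{\bf Step 2.} {\it Charts exist.}

The bundle $F$ is the image of an equivariant idempotent on $W\otimes\cO_P$, for some representation $W$. Let $D$ be the smooth affine $G$-scheme of idempotents of $W$ of rank equal to $\rank F$. We get a closed embedding $P\to V\times D$. By Lemma \ref{l23}, after shrinking, the zero scheme of a slicing section for $V\times D\to V$ is \'etale over $V$. Replace $V$ by this zero scheme. This changes neither $I/I^2$ nor $\Omega^\bullet$, and now $F$ extends to a bundle $E^\vee$ on $V$, the image of the tautological idempotent.

Lift $E^\vee\to F\to I/I^2$ to a map $s:E^\vee\to I$. By Nakayama's lemma $s$ is surjective near $P$. After shrinking, $(\cV,E,s)$ is a chart.

\smallskip\noindent{\bf Step 3.} {\it Two charts $(\cV,E,s)$ and $(\cV,E',s')$ on the same ambient stack are isomorphic after shrinking.}

Put $F=E^\vee|_P$ and $F'=E'^\vee|_P$. Let $\Phi$ and $\Phi'$ be the chain maps from $[F\to\Omega^\bullet]$ and $[F'\to\Omega^\bullet]$ to \eqref{e21}. By hypothesis there is a quasi-isomorphism $\alpha$ between these two complexes, with $\Phi'\alpha-\Phi={\rm d}h+h{\rm d}$ for some homotopy $h$.

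Since $\Phi'$ is surjective in each degree, $h=\Phi'h'$ for some $h'$. Replacing $\alpha$ by $\alpha-{\rm d}h'-h'{\rm d}$, we get $\Phi'\alpha=\Phi$ exactly. So $\alpha$ is the identity on $\Omega^\bullet$. Being a quasi-isomorphism, it is an isomorphism $F\to F'$ in degree $-1$.

Lift this isomorphism to $\tilde\alpha:E^\vee\to E'^\vee$. Then $s'\tilde\alpha-s$ takes values in $I^2$. The map $s':I\cdot E'^\vee\to I^2$ is surjective, so $s'\tilde\alpha-s=s'u$ for some $u:E^\vee\to I\cdot E'^\vee$. Now $\tilde\alpha-u$ intertwines $s$ and $s'$. It is invertible along $P$, and hence after shrinking.

\smallskip\noindent{\bf Step 4.} {\it Any two ambient stacks $\cV_i=[V_i/G_i]$, $i=1,2$, receive smooth affine morphisms from a third, compatibly with the embeddings of $\cM$.}

Write $\cM=[P_i/G_i]$, and put $P_3=P_1\times_\cM P_2$. This is an affine $G_1\times G_2$-scheme. It is a $G_2$-torsor over $P_1$ and a $G_1$-torsor over $P_2$. Embed it equivariantly in a representation $U$. This gives a closed embedding
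\[
P_3\subseteq V_3:=V_1\times_BV_2\times U.
\]
The $G_2$-orbits in $P_3$ are closed and free. So by Property \ref{pr22}(iv), $V_3\to V_3\git G_2$ is a $G_2$-torsor over a $G_1$-invariant neighbourhood of $P_1$. The same holds with the indices exchanged.

Shrink $V_3$ about $P_3$ so that both quotient maps are torsors everywhere, and put $\cV_3=[V_3/G_1\times G_2]$. Then $\cV_3=[(V_3\git G_2)/G_1]$, and $V_3\git G_2\to V_1$ is a smooth morphism of affine schemes. So $\cV_3\to\cV_1$ is smooth and affine, and likewise $\cV_3\to\cV_2$.

\smallskip
Given two charts, use Step 4 and Proposition \ref{p31}(b) to move both to a common ambient stack, without changing their classes. By Step 3 they then have the same class. \qed

\subsection{Proof of Proposition \ref{p33}}\label{s53}

Let $([V/G],E,s)$ be a chart, with zero scheme $P$ and ideal $I$. We will show that all perturbations of $s$ come from \'etale changes of coordinates on $V$ and $E$.

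Let $T$ be the affine $G$-scheme of triples $(v_1,v_2,u)$, where $v_1,v_2\in V$ and $u:E_{v_2}\to E_{v_1}$ is a linear isomorphism. It has smooth projections $q_1,q_2:T\to V$, with a common section $e:v\mapsto(v,v,{\rm id})$. Put
\[
\sigma=u(q_2^*s)\in\Gamma(T,q_1^*E)^G,
\]
so that $e^*\sigma=s$. The bundle $N=e^*T_{q_1}$ is an extension of $TV$ by $\End E$. Differentiating $\sigma$ along the fibres of $q_1$ gives a map $\delta:N\to E$. On $\End E$ this is $c\mapsto c(s)$, with image $I\cdot E$. Modulo $I$ it induces ${\rm d}s:TV|_P\to E|_P$. Thus $\Coker\delta=\Ob$ by \eqref{e22}, and the hypothesis says that $\delta$ is surjective on invariant sections.

Choose a finite-dimensional space $A$ of invariant sections of $T_{q_1}$ whose restrictions along $e$ generate $\Gamma(V,N)^G$ over $\cO(Y)$. Then $a\mapsto\delta(a):=\delta(e^*a)$ makes $A$ a perturbation space for $E$. By Proposition \ref{p31}(a) we may use it to compute the class. Let $\kappa$ be a slicing section for $q_1$ along $e(V)$, and put
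\[
S=\{\kappa=a\}\subseteq T\times A.
\]
This contains $V=e(V)\times\{0\}$. Its tangent vectors along $V$ are the pairs $({\rm d}e(w)+e^*\dot a,\ \dot a)$, for $w\in TV$ and $\dot a\in A$. Hence both maps
\[
(q_1,a),\ (q_2,a):S\longrightarrow V\times A
\]
are \'etale along $V$, and both restrict to the inclusion of $V\times\{0\}$. Shrink $S$ about $V$ so that both are strongly \'etale and $\{a=0\}=V$. Put $\Sigma=S\git G$, and let $\mathfrak m\subset\cO(\Sigma)$ be the ideal generated by the coordinates of $a$.

By the definition of $\delta$, the invariant section $\sigma-q_1^*(s+\delta(a))$ on $S$ vanishes to second order along $V$. So it lies in $\mathfrak m^2\cdot\Gamma(S,q_1^*E)^G$. By Property \ref{pr22}(ii), the module $\Gamma(S,q_1^*E)^G$ is generated by $\delta(A)$. Therefore there is a morphism $\gamma:\Sigma\to A$ with
\begin{equation}\label{e51}
\sigma=q_1^*\bigl(s+\delta(\gamma)\bigr),\qquad \gamma\equiv a\pmod{\mathfrak m^2}.
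\end{equation}
The map $q_1:\Sigma\to Y$ is smooth, and $\gamma$ and $a$ have the same derivative along $Y=\{a=0\}$. So after shrinking again, $(q_1,\gamma):\Sigma\to Y\times A$ is \'etale and $\{\gamma=0\}=Y$.

Let $Z'\subseteq\Sigma$ be the reduced closure of the zero set of $\sigma$ in $\Sigma^\fr$. By strong \'etaleness, $\Sigma^\fr$ is the preimage of $Y^\fr$ under both $q_1$ and $q_2$. Equation \eqref{e51} and the definition of $\sigma$ give two descriptions of $Z'$:
\[
Z'=(q_1,\gamma)^{-1}(Z)=(q_2,a)^{-1}\bigl(\ov{M^\fr}\times A\bigr).
\]
By the first description and (R2), the class of the chart is $[\res Z',\dim A,\gamma,t]$. By the second, $\res Z'$ is \'etale over $\res\ov{M^\fr}\times A$. So $a:\res Z'\to A$ is smooth, with zero fibre $\res\ov{M^\fr}$. By \eqref{e51}, $\gamma$ has the same zero fibre as $a$, and the same derivative along it. Rule (R1) now cancels all the equations, leaving $[\res\ov{M^\fr}\to M]$. \qed

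\end{document}
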